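\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\CB}{\mathcal{CB}}
\newcommand{\ba}{\mathbf a}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\begin{center}
{\LARGE\bf Vertex operator algebras and $G$-functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{center}\textbf{Abstract}\end{center}

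We prove that the genus zero conformal blocks of a simple self-dual $C_2$-cofinite vertex operator algebra are linear combinations of $G$-functions in the sense of Siegel. Neither rationality nor a field of definition is assumed. More generally, the simple constituents of the flat connections attached to any finite braided tensor category are defined over number fields, and have $p$-adic radius of convergence one at almost all primes. In particular, their $p$-curvatures are nilpotent.

The proof rests on a rigidity theorem for families of local systems on configuration spaces that are compatible with the collision of points. This theorem takes the place of Ocneanu rigidity when the category is not semisimple.

\tableofcontents

\section*{Introduction}

The classical examples of conformal blocks are periods. Let
\[
X_n=\{(z_1,\dots,z_n)\in\C^n\mid z_i\ne z_j\text{ for }i\ne j\}.
\]
For an affine vertex operator algebra, the blocks on $X_n$ satisfy the Knizhnik--Zamolodchikov equations and are given by hypergeometric integrals \cite{SV,BFM}. For the Virasoro minimal models there are the integrals of Dotsenko and Fateev \cite{DF}.

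Differential equations of geometric origin have strong arithmetic properties. Their $p$-curvatures are nilpotent \cite{Ka}, and their power series solutions are $G$-functions \cite{An}. Recall that $\sum b_ms^m\in\Qb[[s]]$ is a \emph{$G$-function} if it satisfies a linear differential equation over $\Qb(s)$ and, for some constant $B$, the absolute values of the conjugates of $b_m$ and the least common denominator of $b_0,\dots,b_m$ are at most $B^{m+1}$. The Bombieri--Dwork conjecture predicts that, conversely, all $G$-functions come from geometry.

For a general vertex operator algebra $V$ no integral formula is known, but the structure of the blocks is well understood. Moriwaki \cite{Mo} showed that modules $M_0,\dots,M_n$ with suitable finiteness properties define an algebraic connection $D_{M_{[0;n]}}$ on $X_n$, and that its solution sheaf $\CB_{M_{[0;n]}}$ is compatible with the insertion of one configuration into another. When $V$ is simple, self-dual and $C_2$-cofinite, the monodromy is governed by a finite braided tensor category \cite{Hu,HLZ,GZ,Mc}.

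This paper shows that this structure alone forces the arithmetic behaviour seen in the examples. The following statement is proved as Theorem \ref{thm_voa}.

\begin{mainthm}
Let $V$ be a simple self-dual $C_2$-cofinite vertex operator algebra of CFT type. Let $f$ be a matrix coefficient of a conformal block of $V$ on $X_n$. Then $f$ is a solution of a connection on $X_n$ which is defined over a number field and has $v$-adic radius of convergence one for almost all places $v$.

In particular, every four-point block is a finite sum
\[
\langle m_0,\mathcal Y_1(m_1,1)\mathcal Y_2(m_2,s)m_3\rangle=\sum_j c_j\,s^{\alpha_j}(\log s)^{k_j}F_j(s),
\]
where $c_j\in\C$, $\alpha_j\in\Q$, $k_j\in\Z_{\ge0}$ and the $F_j$ are $G$-functions.
\end{mainthm}

Solving a regular singular equation term by term gives, in general, denominators as large as a power of $m!$. The theorem says that for conformal blocks they cancel down to geometric growth. It is deduced from a result on arbitrary finite braided tensor categories (Theorem \ref{thm_cat}). As far as we know, both statements are new even for rational vertex operator algebras and fusion categories. We do not prove that the blocks are of geometric origin, and we treat only genus zero.

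There are two close precedents. Godfard \cite{Go} proved that the blocks of a braided fusion category carry variations of Hodge structure. His idea is to apply Simpson's argument for rigid local systems to all the blocks at once, using Ocneanu rigidity \cite{ENO}. Esnault and Groechenig \cite{EG} proved that a rigid connection on a projective variety has nilpotent $p$-curvature and a Frobenius structure for almost all $p$. Their idea is to let Frobenius act on a finite set of connections. We use both ideas. However, a single conformal block need not be rigid, and Ocneanu rigidity fails for non-semisimple categories. A different source of finiteness is therefore required.

\subsection*{0.1. Factorizable families}
Let one point $z$ move while the others, $w_1,\dots,w_N$, stay fixed. The blocks then form a local system on $\C\setminus\{w_1,\dots,w_N\}$. If two of the $w_j$ collide, or one of them goes to $\infty$, this local system degenerates into local systems with fewer points, with multiplicities given by the fusion rules. We retain only the resulting identities of characters, and call a collection of local systems satisfying them a \emph{factorizable family}. No associator is part of the data. This makes it easy to check that an operation preserves such families.

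\subsection*{0.2. Rigidity}
Regard the coefficients as $p$-adic numbers. The theory of harmonic maps to buildings \cite{GS,BDDM,DM} attaches holomorphic differentials $q_k$ of degree $k$ to a local system, and their vanishing bounds the monodromy. This principle is well known; see for example \cite{BKT}. Here such differentials do exist on each curve, so their vanishing has to come from the family.

Put $t_j=1/w_j$, evaluate $q_k$ at $z=0$, and average over the output label with Frobenius--Perron weights. The key observation is that the result is a \emph{polynomial} of degree $k$ in the $t_j$, however many points there are. Each of its monomials involves at most $k$ points. Adding one more point and letting it collide shows that the coefficients vanish. It follows that the traces of the monodromy are algebraic integers, and that only finitely many characters occur (Theorem \ref{thm_rigid}).

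\subsection*{0.3. From rigidity to $G$-functions}
For almost all $p$, pullback by Frobenius carries a factorizable family of connections to another one. It replaces the $p$-adic radius of convergence $R$ by $R^{1/p}$. Since only finitely many radii can occur, $R=1$. The theorem of Bombieri and Andr\'e then gives $G$-functions.

\medskip
Section \ref{sec_pre} recalls conformal blocks and radii of convergence. Section \ref{sec_fam} defines factorizable families, and Section \ref{sec_rigid} proves their rigidity. Section \ref{sec_frob} treats Frobenius pullback. The main results are deduced in Section \ref{sec_main}. Appendix A proves the properties of harmonic maps used in Section \ref{sec_rigid}.

\section{Preliminaries}\label{sec_pre}

\subsection{Notation}
\begin{itemize}
\item[$X_I$:] the space of injective maps $I\to\C$, for a finite set $I$; we write $X_n=X_{[n]}$, where $[n]=\{1,\dots,n\}$.
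\item[$\Sigma_w$:] the curve $\C\setminus\{w_j\}_j$, for a configuration $w$; we put $w_\infty=\infty$.
\item[$\cL|_w$:] the restriction of a local system $\cL$ on $X_I$ to the fibre $\Sigma_w$ of $X_I\to X_{I\setminus i}$; the moving index $i$ will be clear from the context.
\item[$\sim$:] the relation of having the same composition factors, with multiplicity, over an algebraic closure of the coefficient field. For local systems it means equality of characters.
\end{itemize}
A \emph{connection} is an algebraic vector bundle with an integrable connection. By \cite{De}, taking horizontal sections identifies regular complex connections with local systems. A local system on a smooth algebraic curve is \emph{quasi-unipotent} if the eigenvalues of its monodromy around each puncture are roots of unity.

\subsection{Braided tensor categories and conformal blocks}
Let $\cC$ be a finite braided tensor category over $\C$, in the sense of \cite{EGNO}. Thus $\cC$ is rigid, but it need not be semisimple. Let $\Lambda$ be the set of simple objects and $P_c$ the projective cover of $c\in\Lambda$. Put $N_{ab}^c=[a\otimes b:c]$. The Frobenius--Perron dimensions satisfy
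\begin{equation}\label{eq_dim}
d_a>0,\qquad d_ad_b=\sum_cN_{ab}^c\,d_c.
\end{equation}
By a theorem of Etingof \cite{Et}, the eigenvalues of the double braiding of any two objects are roots of unity.

Objects $(Y_i)_{i\in I}$ determine a local system $\cT(Y)$ on $X_I$ with values in $\cC$. Its fibre is $\bigotimes_iY_i$, and pure braids act through the braiding (see \cite[\S2.2]{Mo}). It is exact in each $Y_i$ and compatible with relabelling of the points.

Let $V$ be a simple self-dual $C_2$-cofinite vertex operator algebra of CFT type. Its grading-restricted generalized modules form a finite abelian braided monoidal category \cite{Hu,HLZ}, which is rigid by \cite[Theorem 1.3]{Mc}. For modules $M_0,\dots,M_n$ with $n\ge2$, let $D_{M_{[0;n]}}$ be the $D$-module of \cite[\S4.1]{Mo}. A \emph{conformal block} is a local holomorphic solution $\Phi$ of $D_{M_{[0;n]}}$. Its \emph{matrix coefficients} are the functions $\Phi(m)$ for $m\in M_0^\vee\otimes M_1\otimes\dots\otimes M_n$. We need the following combination of known results.

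\begin{prop}\label{prop_cb}
$D_{M_{[0;n]}}$ is a regular connection on $X_n$, and
\[
\CB_{M_{[0;n]}}\cong\Hom(\cT(M_1,\dots,M_n),M_0).
\]
\end{prop}
\begin{proof}
It is a connection by \cite[\S4.2]{Mo}. Compactify $X_n\cong\mathbb A^1\times\mathbb G_m\times\mathcal M_{0,n+1}$ by $\PP^1\times\PP^1\times\overline{\mathcal M}_{0,n+1}$. By \cite[\S\S4.3, 4.5]{Mo}, in the coordinates $(z_A,x_A,\zeta_e)$ of a binary tree $A$, a matrix coefficient is a finite sum of convergent power series in the $\zeta_e$, multiplied by polynomials in $z_A$ and by powers and logarithms of $x_A$ and the $\zeta_e$. Every boundary divisor meets one of these charts. Hence the solutions have moderate growth along an open part of each boundary divisor, and the connection is regular \cite{De}.

Composition of intertwining operators maps $\Hom(M_1\boxtimes(\cdots\boxtimes M_n),M_0)$ to the space of blocks \cite[\S5.3]{Mo}. This map is bijective by \cite[\S7.3]{Mo} if $V$ is rational, and by the sewing-factorization theorem \cite{GZ} in general. The braiding and the associator are defined by analytic continuation for two and three points. They generate the parenthesized braid operad, and composition commutes with analytic continuation \cite[\S6.5]{Mo}. So the bijection respects monodromy.
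\end{proof}

\subsection{Solvable connections and $G$-functions}
Let $\cE$ be a connection on an open subset of $\mathbb A^n$ over a finite extension $K$ of $\Q_p$. Let $\mathcal F$ be the completion of $K(z_1,\dots,z_n)$ for the Gauss norm, and put $\nabla_i=\nabla(\partial/\partial z_i)$. Using the operator norm on $\cE\otimes\mathcal F$, define
\[
R_i(\cE)=\liminf_{m\to\infty}\|\nabla_i^m/m!\|^{-1/m}\in(0,1].
\]
This radius is unchanged by duality and by isometric extension of the constants. It is the minimum of the radii of the composition factors \cite[\S6.2]{Ke}. We call $\cE$ \emph{solvable} if $R_i(\cE)=1$ for all $i$. A connection over a number field is \emph{globally solvable} if it is solvable at all but finitely many finite places.

\begin{lem}\label{lem_solv}
Let $\cE$ be a globally solvable connection on $X_n$.
\begin{enumerate}
\item The $p$-curvature of $\cE$ is nilpotent at almost all places.
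\item If $U\subset\mathbb A^1$ is open and $g:U\to X_n$ is defined over $\Qb$, then $g^*\cE$ is globally solvable.
\end{enumerate}
\end{lem}
\begin{proof}
Spread $\cE$ out to a projective module, stable under the $\nabla_i$, over the ring of functions on $X_n$ with coefficients integral outside finitely many places. At any other place, this lattice defines the Gauss norm. Solvability gives $\|\nabla_i^m\|\to0$. So $\nabla_i$ is nilpotent on the reduction, which proves (1).

Let $e$ be a section and $\eta<1$. Solvability gives $\|\nabla^\alpha e/\alpha!\|\le C\eta^{-|\alpha|}$ for all multi-indices $\alpha$. At almost all places $g^*$ does not increase norms. By the chain rule, the $m$-th divided derivative of $g^*e$ is a combination of the $g^*(\nabla^\alpha e/\alpha!)$ with $|\alpha|\le m$, with coefficients of norm at most one. Its norm is therefore at most $C\eta^{-m}$. This proves (2).
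\end{proof}

A globally solvable connection on a curve satisfies Bombieri's condition, so the following classical theorem applies to it.

\begin{thm}[{\cite[Chapters IV, V]{An}, \cite[Chapter VII]{DGS}}]\label{thm_G}
Let $\cE$ be a globally solvable connection on an open subset of $\mathbb A^1$. Let $e$ be a section defined over $\Qb$ and $\Phi$ a local holomorphic solution. Let $s_0\in\PP^1(\Qb)$, and let $s$ be the standard local coordinate centred at $s_0$. Then any continuation of $\Phi(e)$ to a sector at $s_0$ is a finite $\C$-linear combination of functions $s^\alpha(\log s)^kF(s)$, where $\alpha\in\Q$, $k\in\Z_{\geq0}$ and $F$ is a $G$-function.
\end{thm}

\section{Factorizable families of local systems}\label{sec_fam}

In this section we isolate the properties of conformal blocks that the proof uses. We fix $\Lambda$, $N_{ab}^c$ and $d_a$ as above. For $\ba\in\Lambda^I$, let $r_c(\ba)$ be the multiplicity of $c$ in $\bigotimes_ia_i$, and put $r(\ba)=\sum_cr_c(\ba)$.

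\subsection{Definition}
Let $\cL$ be a local system on $X_I$, and fix the moving index $i\in I$. Let
\[
j\in I\setminus i,\qquad l\in(I\setminus\{i,j\})\cup\{\infty\},\qquad w\in X_{I\setminus\{i,j\}}.
\]
Choose a small disc around $w_l$ in $\PP^1$, and add to $w$ a point $w_j\neq w_l$ in this disc. Restrict $\cL$ to the complement of the disc in the fibre over the enlarged configuration. This complement is a deformation retract of $\Sigma_w$. We thus obtain a local system $\partial_{jl}\cL$ on $\Sigma_w$, well defined up to isomorphism.

\begin{dfn}\label{def_fam}
A \emph{factorizable family} of level $L$ and order $\nu$ consists of complex local systems $\cL_c(\ba)$ of rank $r_c(\ba)$ on $X_I$, for $\emptyset\ne I\subset[L]$, $\ba\in\Lambda^I$ and $c\in\Lambda$. They must satisfy the following conditions for every moving index $i\in I$ and all $j,l,w$.
\begin{enumerate}
\item[(F1)] The eigenvalues of the monodromy of $\cL_c(\ba)|_w$ around the punctures are $\nu$-th roots of unity.
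\item[(F2)] Let $l\ne\infty$, and let $\ba^b\in\Lambda^{I\setminus j}$ be obtained from $\ba$ by deleting $a_j$ and replacing $a_l$ by $b$. Then
\[
\partial_{jl}\cL_c(\ba)\sim\bigoplus_b\bigl(\cL_c(\ba^b)|_w\bigr)^{\oplus N_{a_la_j}^b}.
\]
\item[(F3)] $\displaystyle\partial_{j\infty}\cL_c(\ba)\sim\bigoplus_b\bigl(\cL_b(\ba|_{I\setminus j})|_w\bigr)^{\oplus N_{ba_j}^c}$.
\end{enumerate}
\end{dfn}

These conditions depend only on characters. Since configuration spaces are connected, each of them holds for all $w$ if it holds for one.

\subsection{The family of a braided tensor category}
\begin{prop}\label{prop_family}
For every $L$, the local systems $\cL_c(\ba)=\Hom(P_c,\cT(\ba))$ form a factorizable family of level $L$ and some order $\nu$.

For any objects $Y,Y_1,\dots,Y_n$, each simple constituent of $\Hom(Y,\cT(Y_1,\dots,Y_n))$, or of the dual of $\Hom(\cT(Y_1,\dots,Y_n),Y)$, is a constituent of some $\cL_c(\ba)$ with $\ba\in\Lambda^{[n]}$.
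\end{prop}
\begin{proof}
A loop of $z_i$ around $w_j$ acts by a conjugate of the double braiding of $a_i$ with $a_j$. A loop around $\infty$ acts by a conjugate of the inverse double braiding of $a_i$ with the product of the other objects. Only finitely many such maps occur for a given $L$, so Etingof's theorem gives (F1).

By the hexagon identities, $\partial_{jl}\cT(\ba)$ is the local system in which the points $l$ and $j$ are replaced by one point labelled $a_l\otimes a_j$. A composition series of this object gives (F2), because $\cT$ and $\Hom(P_c,-)$ are exact.

Similarly, $\partial_{j\infty}\cT(\ba)=\cT(\ba|_{I\setminus j})|_w\otimes a_j$. The functor $\Hom(P_c,-\otimes a_j)$ is exact, and its value at $b\in\Lambda$ has dimension $N_{ba_j}^c$. It is therefore represented by $\bigoplus_bP_b^{\oplus N_{ba_j}^c}$. This gives (F3).

For the last assertion, write $Y$ as a quotient of a projective object, or embed it in an injective object. If $J_c$ is the injective hull of $c$, then $\Hom(-,J_c)^*\cong\Hom(P_c,-)$. Now use composition series of the $Y_i$.
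\end{proof}

\section{Rigidity of factorizable families}\label{sec_rigid}

In this section we show that factorizable families have only finitely many characters. We fix a prime $p$ and a field isomorphism $\C\cong\Qb_p$, and regard all local systems as $p$-adic. Fundamental groups of varieties are finitely generated, so each local system is defined over a finite extension of $\Q_p$.

\subsection{Spectral differentials}
The analytic input is collected in the following proposition, which is proved in Appendix A.

\begin{prop}\label{prop_spec}
To each quasi-unipotent $\Qb_p$-local system $\cL$ on a smooth complex algebraic curve $S$ one can attach holomorphic differentials $q_k(\cL)$ of degree $k\ge1$ on $S$ with the following properties.
\begin{enumerate}
\item[(S1)] The $q_k(\cL)$ depend only on the character of $\cL$. They are additive in direct sums, compatible with isomorphisms of curves, and zero for trivial local systems. At each point of a dense open set there are complex numbers $\lambda_1,\dots,\lambda_{\mathrm{rk}\,\cL}$ such that $q_k(\cL)=\sum_h\lambda_h^k\,dz^k$ for all $k$.
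\end{enumerate}
Let now $\cL$ be a local system on $X_I$ which is quasi-unipotent on the fibres of $X_I\to X_{I\setminus i}$, for every $i$.
\begin{enumerate}
\item[(S2)] The function $q_k(\cL|_w)(z)/dz^k$ is holomorphic in $(z,w)\in X_I$.
\item[(S3)] Suppose that $\partial_{jl}\cL$ is quasi-unipotent. Let $w^{(h)}\in X_{I\setminus i}$ be a sequence whose coordinates other than the $j$-th converge to $w\in X_{I\setminus\{i,j\}}$, while $w_j^{(h)}\to w_l$ in $\PP^1$. Then $q_k(\cL|_{w^{(h)}})\to q_k(\partial_{jl}\cL)$ locally uniformly on $\Sigma_w$.
\item[(S4)] If $q_k(\cL|_w)=0$ for all $i$, $w$ and $k$, then all traces of the monodromy of $\cL$ have $p$-adic absolute value at most one.
\end{enumerate}
\end{prop}

\subsection{Polynomiality and vanishing}
Take a factorizable family of level $L$. Fix the moving index $i$, its label $a_i$, and the degree $k$. For $J\subset[L]\setminus i$ and $y\in\Lambda^J$, let $\ba$ be the labelling of $J\cup i$ given by $y$ and $a_i$. For distinct non-zero numbers $(t_j)_{j\in J}$, put $w_j=1/t_j$ and
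\[
Q^J(t;y)=\Bigl(\prod_{j\in J}d_{y_j}\Bigr)^{-1}\sum_cd_c\,\frac{q_k(\cL_c(\ba)|_w)}{dz^k}\Big|_{z=0}.
\]

\begin{lem}\label{lem_poly}
$Q^J(t;y)$ is a homogeneous polynomial of degree $k$ in $t$, possibly zero, and $Q^\emptyset=0$. For distinct $j,l\in J$,
\begin{align}
Q^J(t;y)|_{t_j=0}&=Q^{J\setminus j}(t;y|_{J\setminus j}),\label{eq_zero}\\
Q^J(t;y)|_{t_j=t_l}&=\sum_b\pi_b\,Q^{J\setminus j}(t;y^b),\qquad\pi_b=\frac{N_{y_ly_j}^b\,d_b}{d_{y_l}d_{y_j}}.\label{eq_diag}
\end{align}
The numbers $\pi_b$ are non-negative and have sum one.
\end{lem}
\begin{proof}
The statement on $\pi_b$ is \eqref{eq_dim}. We have $Q^\emptyset=0$ because $\C$ is simply connected.

By (S2), $Q^J$ is holomorphic outside the hyperplanes $t_j=0$ and $t_j=t_l$. Consider a point lying on exactly one of them. The relevant local systems $\partial_{jl}\cL_c(\ba)$ or $\partial_{j\infty}\cL_c(\ba)$ are quasi-unipotent by (F1)--(F3). By (S3), $Q^J$ has a limit at this point. By (S1), (F2), (F3) and \eqref{eq_dim}, the limit is the right-hand side of \eqref{eq_zero} or \eqref{eq_diag}. The extension theorems of Riemann and Hartogs now show that $Q^J$ is entire.

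For $\mu\in\C^\times$, multiplication by $\mu$ maps $\Sigma_w$ onto $\Sigma_{\mu w}$. It identifies the two restrictions of $\cL_c(\ba)$, because $\C^\times$ is connected. Since $q_k$ is a differential of degree $k$, we get $Q^J(\mu t;y)=\mu^kQ^J(t;y)$. An entire function with this property is a homogeneous polynomial of degree $k$.
\end{proof}

\begin{lem}\label{lem_vanish}
If $k\le L-2$, then $Q^J(t;y)=0$ for all $J$ and $y$.
\end{lem}
\begin{proof}
Suppose not. Among the monomials that occur with a non-zero coefficient in some $Q^J(t;y)$, choose one, $t^m$, involving as many variables as possible. By \eqref{eq_zero} we may assume that $J$ is exactly the support of $m$. Then $1\le|J|\le k$, so we can choose $j\in J$ and $l\in[L]\setminus(J\cup i)$.

Put $J'=(J\setminus j)\cup l$, and let $t^{m'}$ be $t^m$ with $t_j$ replaced by $t_l$. Keep the labels on $J\setminus j$ fixed. Let $f(b)$ be the coefficient of $t^m$ in $Q^J$ when $j$ has label $b$. Let $g(b)$ be the coefficient of $t^{m'}$ in $Q^{J'}$ when $l$ has label $b$. By the choice of $m$, the function $f$ is not zero.

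Apply \eqref{eq_diag} to $Q^{J\cup l}$, with arbitrary labels $y_j$ and $y_l$, and compare the coefficients of $t^{m'}$. On the left, a contributing monomial that contains both $t_j$ and $t_l$ involves $|J|+1$ variables, so its coefficient is zero. Only $t^m$ and $t^{m'}$ remain, and their coefficients are given by \eqref{eq_zero}. Thus
\[
f(y_j)+g(y_l)=\sum_b\pi_b\,g(b).
\]
The right-hand side is an average of values of $g$, and $\Lambda$ is finite. Choosing $y_l$ to maximize $\mathrm{Re}\,g$ gives $\mathrm{Re}\,f(y_j)\le0$. Choosing it to minimize $\mathrm{Re}\,g$ gives the opposite inequality. The same argument applies to the imaginary part. Hence $f=0$, a contradiction.
\end{proof}

\subsection{Finiteness}
\begin{thm}\label{thm_rigid}
Fix $\nu$, $\ba\in\Lambda^{[n]}$ and $L\ge\max\{n,r(\ba)+2\}$. Consider all factorizable families of level $L$ and order $\nu$.
\begin{enumerate}
\item The traces of the monodromy of $\cL_c(\ba)$ are algebraic integers.
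\item Only finitely many characters occur as the character of $\cL_c(\ba)$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $p$, an isomorphism $\C\cong\Qb_p$, and a moving index $i$. By Lemma \ref{lem_vanish} and translation of the configuration,
\[
\sum_cd_c\,q_k(\cL_c(\ba)|_w)=0\qquad\text{on }\Sigma_w,\text{ for }1\le k\le r(\ba).
\]
At a general point, (S1) turns this into $\sum_{c,h}d_c\lambda_{c,h}^k=0$, a sum with $r(\ba)$ terms. Group the terms with the same non-zero value of $\lambda_{c,h}$. Each group has positive total weight. The Vandermonde determinant shows that there is no such group. Hence $q_k(\cL_c(\ba)|_w)=0$ for all $c$ and all $k$.

By (S4), every trace has absolute value at most one. This holds for every $p$ and every isomorphism $\C\cong\Qb_p$. A complex number with this property is an algebraic integer, which proves (1).

After choosing base points and bases, the families form an affine algebraic set, because (F1)--(F3) are polynomial conditions on the monodromy matrices. The trace of a fixed loop on $\cL_c(\ba)$ is a regular function on this set. By (1) it takes only countably many values, so it is constant on each irreducible component. There are finitely many components, which proves (2).
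\end{proof}

\section{Frobenius pullback of factorizable families}\label{sec_frob}

In this section we express Definition \ref{def_fam} in terms of algebraic connections, and show that it is preserved by Frobenius pullback. We fix $L$ and $\nu$.

\subsection{Algebraic families}
For each $I\subset[L]$, choose a smooth projective compactification $\overline X_I$ of $X_I$ over $\Q$ with simple normal crossing boundary. A \emph{log connection} is a vector bundle with an integrable connection having logarithmic poles along the boundary. For each instance of (F1)--(F3), choose a configuration $w$ with rational coordinates. The fibre $\Sigma_w$ extends to a map from $\PP^1$ to the relevant compactification. We write $\cE|_w$ for the pullback of a log connection $\cE$ along this map.

For (F2) and (F3), consider the configuration with $z_i=z$, with $z_j=w_l+\epsilon$ (or $z_j=1/\epsilon$ if $l=\infty$), and with the other points at $w$. This defines a map to $X_I$ from an open subset $Z^\circ$ of $\mathbb A^1\times\mathbb G_m$. Choose a smooth projective surface $Z\supset Z^\circ$ over $\Q$, with simple normal crossing boundary, that maps to $\overline X_I$ and, by $(z,\epsilon)$, to $\PP^1\times\PP^1$.

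Let $\Gamma\cong\PP^1$ be the strict transform of $\{\epsilon=0\}$. We take as its boundary the points where it meets the other boundary components. Near each point of $\Gamma$ there are coordinates $x,x'$ over $\Q$ such that
\begin{equation}\label{eq_chart}
\Gamma=\{x'=0\},\qquad\epsilon=x'x^{e}\quad(e\ge0),
\end{equation}
where $x$ is a unit or an equation of the other boundary component. Pull a log connection $\cE$ back to $Z$, restrict it to $\Gamma$, and set $d\log\epsilon=0$. The result is a log connection $\partial_{jl}\cE$ on $\Gamma$.

\begin{lem}\label{lem_alg}
Let $\cE_c(\ba)$ be complex log connections of rank $r_c(\ba)$ on the $\overline X_I$. Their horizontal sections form a factorizable family if and only if the following hold.
\begin{enumerate}
\item The eigenvalues of the residues of $\cE_c(\ba)|_w$ lie in $\nu^{-1}\Z$.
\item The relations {\rm(F2)} and {\rm(F3)} hold for the $\cE_c(\ba)$, as relations between connections on the interior of $\Gamma$.
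\end{enumerate}
\end{lem}
\begin{proof}
The eigenvalues of a local monodromy are $e^{-2\pi\sqrt{-1}\alpha}$, where $\alpha$ runs over the eigenvalues of the residue. So (1) is equivalent to (F1).

Let $\gamma$ be a loop in the interior of $\Gamma$. The trace of the monodromy of $\nabla(\partial/\partial z)$ along $\gamma\times\{\epsilon\}$ is continuous at $\epsilon=0$, and constant for small $\epsilon\ne0$. Hence $\partial_{jl}\cE$ has the same character as the local system defined in Section \ref{sec_fam}. Two regular connections have the same composition factors if and only if their characters agree.
\end{proof}

The conditions of Lemma \ref{lem_alg} make sense over any field of characteristic zero. They are invariant under isomorphisms and extensions of the field. We call a collection satisfying them an \emph{algebraic family}. By Deligne's extension theorem \cite{De}, every factorizable family comes from a complex algebraic family.

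\begin{lem}\label{lem_descent}
Let $\ba$ and $L$ be as in Theorem \ref{thm_rigid}. For every complex algebraic family $\cE$ there is an algebraic family $\cE'$ over a number field such that $\cE'_c(\ba)\otimes\C\sim\cE_c(\ba)$ on $X_n$ for all $c$.
\end{lem}
\begin{proof}
The log connections of $\cE$ are defined over a finitely generated $\Qb$-algebra $A\subset\C$. Each point $s$ of the connected variety $(\mathrm{Spec}\,A)(\C)$ gives a collection $\cE^s$ of log connections, whose monodromy traces are continuous in $s$.

The points given by injective maps $A\to\C$ are dense. For such a point, $\cE^s$ is conjugate to $\cE$ by an automorphism of $\C$, so it is an algebraic family. Conditions (F1)--(F3) are closed conditions on traces. Hence every $\cE^s$ is an algebraic family. By Theorem \ref{thm_rigid}(2), the character of $\cE_c^s(\ba)$ does not depend on $s$. Take for $s$ a $\Qb$-point.
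\end{proof}

\subsection{Frobenius pullback}
We recall a standard construction (see \cite[\S II]{Fa}). Let $p$ be odd, and let $O$ be the ring of integers of a finite extension $K$ of $\Q_p$. Let $Y$ be a smooth projective $\Z_p$-scheme with a relative simple normal crossing boundary.

Locally, $Y$ has functions $x_1,\dots,x_d$, each a unit or an equation of a boundary component, such that the $d\log x_h$ form a basis of the logarithmic forms. Let $\theta_h$ be the dual vector fields. A \emph{Frobenius lift} on an open subset of the $p$-adic completion of $Y$ is an endomorphism $\varphi$ which lifts the $p$-th power map and satisfies $\varphi^*x_h\in x_h^p(1+p\mathcal O)$. The map $x_h\mapsto x_h^p$ is an example. We extend $\varphi$ to $Y\otimes O$ linearly.

Let $\cE$ be a coherent sheaf on $Y\otimes O$ with an integrable logarithmic connection. Let $\varphi,\psi$ be two maps to such a chart that agree modulo $p$ and satisfy $\varphi^*x_h/\psi^*x_h\in1+p\mathcal O$. Taylor's formula
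\begin{equation}\label{eq_taylor}
e\otimes1\longmapsto\sum_\alpha\nabla(\theta)^\alpha e\otimes\frac{\xi^\alpha}{\alpha!},\qquad\xi_h=\log\frac{\varphi^*x_h}{\psi^*x_h},
\end{equation}
defines a horizontal isomorphism $\varphi^*\cE\to\psi^*\cE$. The series converges because $p$ is odd and divides $\xi_h$; no nilpotence assumption is needed. These isomorphisms are transitive and independent of the coordinates.

The pullbacks of $\cE$ by local Frobenius lifts therefore glue. By Grothendieck's existence theorem, the result is an algebraic sheaf $F^*\cE$ with logarithmic connection. Frobenius lifts are finite and flat, so $F^*$ is exact and preserves vector bundles and their ranks.

For almost all $p$, the finitely many varieties, maps and charts chosen in the previous subsection extend over $\Z_p$ with all their stated properties. We consider only such $p$.

\begin{lem}\label{lem_frob}
Let $\cE$ and $\cE'$ be log connections over $O$.
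\begin{enumerate}
\item $F^*$ commutes with pullback along maps that send interior to interior.
\item $F^*\partial_{jl}\cE\cong\partial_{jl}F^*\cE$.
\item On $\PP^1$, $F^*$ multiplies the eigenvalues of the residues by $p$.
\item On $\PP^1$, if $\cE\sim\cE'$ on the interior of the generic fibre, then $F^*\cE\sim F^*\cE'$ there.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $g$ be such a map, and let $\varphi,\varphi'$ be lifts on its target and source. Each $g^*x_h$ is a unit times a monomial in boundary equations. So \eqref{eq_taylor} applies to $\varphi g$ and $g\varphi'$. The resulting isomorphisms glue by transitivity.

(2) By (1) we may work on $Z$. On the charts \eqref{eq_chart}, use the lifts $x\mapsto x^p$, $x'\mapsto x'^p$. They preserve $\Gamma$, induce Frobenius lifts on it, and all send $\epsilon$ to $\epsilon^p$. In particular, they preserve the line spanned by $d\log\epsilon$, so pullback commutes with $\partial_{jl}$ on each chart.

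Write \eqref{eq_taylor} for two of these lifts in the basis $d\log x$, $d\log\epsilon$. The logarithm attached to $\epsilon$ is zero. So the formula involves only the logarithmic vector field that kills $\epsilon$. Its restriction to $\Gamma$ is therefore the gluing map of $F^*\partial_{jl}\cE$.

(3) This follows from $d\log x^p=p\,d\log x$.

(4) Enlarge $K$ so that the composition factors are defined over $K$. Call a coherent sheaf with logarithmic connection \emph{negligible} if it vanishes on the interior $U$ of the generic fibre. This means that it is locally killed by a power of $px$, where $x$ is an equation of the boundary. The functor $F^*$ preserves this property.

Every subconnection of $\cE|_U$ is the restriction of a coherent subobject of $\cE$, namely its preimage. Applying this also to graphs of isomorphisms, we see that filtrations on $U$ lift, and that an isomorphism on $U$ lifts to a pair of maps with negligible kernels and cokernels. So $\cE$ and $\cE'$ have filtrations whose graded pieces are matched by such maps. The exact functor $F^*$ preserves this situation.
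\end{proof}

\begin{cor}\label{cor_frob}
Let $\cE_c(\ba)$ be log connections over $O$ whose generic fibres form an algebraic family of level $L$ and order $\nu$. Then the $F^*\cE_c(\ba)$ have the same property.
\end{cor}
\begin{proof}
The first condition of Lemma \ref{lem_alg} is preserved by parts (1) and (3) of Lemma \ref{lem_frob}. The second is preserved by parts (1), (2) and (4).
\end{proof}

\subsection{Global solvability}
\begin{lem}\label{lem_radius}
Let $\cE$ be a log connection on $\overline X_n$ over $O$. Then $R_i(F^*\cE)=R_i(\cE)^{1/p}$.
\end{lem}
\begin{proof}
Put $\omega=p^{-1/(p-1)}$. The lattice $\cE$ is stable under $\nabla_i$, so $R_i(\cE)\ge\omega$. On $X_n$ we may compute $F^*$ with the lift $z_h\mapsto z_h^p$. For $h\ne i$ this is an isometric extension of the constants of $\partial/\partial z_i$, and does not change $R_i$.

It remains to consider the pullback $\varphi^*$ under $z_i\mapsto z_i^p$. By \cite[Lemma 10.3.2]{Ke},
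\[
R_i(\varphi^*\cE)\ge\min\{R_i(\cE)^{1/p},\,pR_i(\cE)\}>\omega.
\]
The theorem of Christol and Dwork \cite[Theorem 10.4.2]{Ke} says that a differential module of radius $R>\omega$ is the pullback of a unique module of radius greater than $\omega^p$, and that the latter has radius $R^p$. For $\varphi^*\cE$, this unique module is $\cE$.
\end{proof}

\begin{thm}\label{thm_solv}
Let $\cL$ be a factorizable family of level $L$. Let $\ba\in\Lambda^{[n]}$, and suppose that $L\ge\max\{n,r(\ba)+2\}$. Then each composition factor of the regular connection of $\cL_c(\ba)$ is defined over a number field and is globally solvable.
\end{thm}
\begin{proof}
By Lemma \ref{lem_descent}, we may assume that $\cL$ comes from an algebraic family over a number field. Let $\cE=\cE_c(\ba)$. A simple connection over $\Qb$ remains simple over $\C$, so it suffices to show that $\cE$ is globally solvable.

At almost all places $v$, all members of the family extend to log connections over the ring of integers of the completion at $v$. By Corollary \ref{cor_frob}, every iterate $F^{*m}\cE$ belongs to an algebraic family of the same level and order. Transport these families to $\C$ by one isomorphism $\Qb_p\cong\C$. By Theorem \ref{thm_rigid}(2), there are $m<m'$ such that
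\begin{equation}\label{eq_period}
F^{*m}\cE\sim F^{*m'}\cE\quad\text{on }X_n.
\end{equation}
The radii depend only on the composition factors. By Lemma \ref{lem_radius},
\[
R_i(\cE)^{1/p^m}=R_i(\cE)^{1/p^{m'}}.
\]
Hence $R_i(\cE)=1$ for all $i$.
\end{proof}

\section{Proof of Main Theorem}\label{sec_main}

We first state the result for tensor categories, and then return to vertex operator algebras.

\begin{thm}\label{thm_cat}
Let $\cC$ be a finite braided tensor category over $\C$, and let $Y,Y_1,\dots,Y_n$ be objects. Let $\cE$ be the regular connection of a simple constituent of $\Hom(Y,\cT(Y_1,\dots,Y_n))$, or of the dual of $\Hom(\cT(Y_1,\dots,Y_n),Y)$.
\begin{enumerate}
\item $\cE$ is defined over a number field and is globally solvable.
\item At almost all places, the $p$-curvature of $\cE$ is nilpotent.
\item At almost all places, $\cE$ defines a convergent isocrystal, each of whose simple constituents is fixed by a power of Frobenius.
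\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop_family}, $\cE$ is a constituent of a member of a factorizable family, and the level of the family can be taken arbitrarily large. So (1) follows from Theorem \ref{thm_solv}, and (2) from Lemma \ref{lem_solv}.

For (3), it suffices to treat the connection $\cE_c(\ba)$ in the proof of Theorem \ref{thm_solv}. Solvability is the convergence condition for the isocrystal. Frobenius pullback is an autoequivalence of the category of convergent isocrystals \cite[Corollary 4.10]{Og}. Hence \eqref{eq_period} shows that $F^{*(m'-m)}$ permutes the finitely many simple constituents.
\end{proof}

\begin{thm}\label{thm_voa}
Let $V$ be a simple self-dual $C_2$-cofinite vertex operator algebra of CFT type. Let $\Phi$ be a conformal block for modules $M_0,\dots,M_n$, and let $m\in M_0^\vee\otimes M_1\otimes\dots\otimes M_n$.
\begin{enumerate}
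\item There is a globally solvable connection $\cE$ on $X_n$ over a number field, with a section $e$ over that field and a solution $\Psi$, such that $\Phi(m)=\Psi(e)$.
\item Let $U\subset\mathbb A^1$ be open, let $g:U\to X_n$ be defined over $\Qb$, and let $s_0\in\PP^1(\Qb)$. In the standard coordinate $s$ centred at $s_0$, every branch of $\Phi(m)\circ g$ is a finite $\C$-linear combination of functions $s^\alpha(\log s)^kF(s)$, where $\alpha\in\Q$, $k\in\Z_{\geq0}$ and $F$ is a $G$-function.
\end{enumerate}
\end{thm}
\begin{proof}
The horizontal sections of $D_{M_{[0;n]}}$ form the dual of its solution sheaf. By Proposition \ref{prop_cb} and Theorem \ref{thm_cat}, $D_{M_{[0;n]}}$ has a composition series with factors $\cE_h\otimes_{\Qb}\C$, where the $\cE_h$ are simple globally solvable connections over $\Qb$. The extensions between these factors need not be defined over $\Qb$.

Let $\mathcal D$ be the ring of differential operators on the affine variety $X_n$ over $\Qb$. Put
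\[
\cE=\mathcal D\cdot m\subset D_{M_{[0;n]}}.
\]
The composition series induces a finite filtration on $\cE$. Its graded pieces are finitely generated, because $\mathcal D$ is Noetherian. The $h$-th piece is a $\mathcal D$-submodule of $\cE_h\otimes_{\Qb}\C$, which is a direct sum of copies of $\cE_h$. So it is a finite direct sum of copies of $\cE_h$.

Thus $\cE$ is a connection over $\Qb$ whose composition factors are globally solvable. It is therefore globally solvable itself. Take $e=m$ and $\Psi=\Phi|_{\cE}$. This proves (1). Part (2) follows from Lemma \ref{lem_solv}(2) and Theorem \ref{thm_G}.
\end{proof}

The formula for four-point blocks in the Introduction is the case $n=3$, $g(s)=(1,s,0)$, $s_0=0$.

\appendix
\section{Harmonic norms}

We prove Proposition \ref{prop_spec}. Lemmas \ref{lem_compare} and \ref{lem_energy} are variants, on curves, of the uniqueness results of \cite{DM}.

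Let $H$ be a vector space of dimension $r$ over a finite extension $K$ of $\Q_p$. Let $\cB(H)$ be the space of ultrametric norms on $H$, that is, the enlarged Bruhat--Tits building of $\GL(H)$. A basis $(e_h)$ determines an apartment, which consists of the norms
\[
\Bigl\|\sum c_he_h\Bigr\|=\max_h|c_h|\exp(\xi_h),\qquad\xi\in\mathbb R^r.
\]
We use the following standard facts \cite{Pa}.
\begin{itemize}
\item $\cB(H)$ is a proper CAT(0) space whose metric is Euclidean on apartments. Any two cells lie in a common apartment. On a cell, the coordinates from two apartments differ by a permutation and a translation.
\item $\GL(H)$ acts properly and cocompactly. The pointwise stabilizer of a bounded set is open.
\item Direct sum and extension of scalars give isometric embeddings that respect the coordinates.
\end{itemize}

A \emph{norm} on a local system with fibre $H$ is an equivariant map from the universal cover to $\cB(H)$. It is \emph{flat} if it is locally constant, and \emph{harmonic} if it locally minimizes the energy $E$. We use the following facts on harmonic maps from Riemann surfaces \cite{GS,KS}.
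\begin{itemize}
\item They are locally Lipschitz, with constants bounded in terms of the energy. They minimize energy under compactly supported variations.
\item The distance between two of them is subharmonic.
\item Locally uniform limits are harmonic, and energy is lower semicontinuous.
\item Outside a closed set of Hausdorff dimension zero, they map locally into an apartment \cite[Theorem 6.4]{GS}.
\end{itemize}

Where a harmonic map $u$ lands in an apartment, its coordinates $\xi_h$ are harmonic functions. Put
\[
q_k(u)=\sum_h\Bigl(\frac{\partial\xi_h}{\partial z}\Bigr)^kdz^k.
\]
This is independent of the apartment, holomorphic and locally bounded. By Painlev\'e's theorem it extends holomorphically across the exceptional set.

\begin{lem}\label{lem_compare}
Let $u,u'$ be harmonic maps from a plane domain to $\cB(H)$, and let $\chi\ge0$ be a test function. Then
\[
\int\chi\,\Bigl|\frac{q_k(u)-q_k(u')}{dz^k}\Bigr|^2\le C\int d(u,u')^2\,\triangle\chi,
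\]
where $C$ depends only on $k$, $r$ and the Lipschitz constants of $u,u'$ on the support of $\chi$.

In particular, $q_k(u)=q_k(u')$ if $d(u,u')$ is constant. Also, $q_k$ is continuous under locally uniform convergence with locally bounded Lipschitz constants.
\end{lem}
\begin{proof}
A level set of a non-constant harmonic function has measure zero. So there is an open set $W$ of full measure on which $u$ and $u'$ each map locally into a single cell. Near a point of $W$, both maps land in one apartment, with coordinates $\xi$ and $\xi'$. There we have
\[
\triangle d(u,u')^2=2|\nabla(\xi-\xi')|^2,\qquad\Bigl|\frac{q_k(u)-q_k(u')}{dz^k}\Bigr|\le C'|\nabla(\xi-\xi')|.
\]
The distribution $\triangle d(u,u')^2$ is a positive measure, so it dominates its restriction to $W$. Integrate against $\chi$.
\end{proof}

\begin{lem}\label{lem_energy}
Let $\cL$ be a quasi-unipotent local system on a smooth algebraic curve $S$, and let $u$ be a harmonic norm of finite energy on $\cL$.
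\begin{enumerate}
\item Near each puncture, $u$ is at bounded distance from a flat norm.
\item If $u'$ is another harmonic norm of finite energy, then $d(u,u')$ is constant and $q_k(u)=q_k(u')$.
\item $E(u)\le E(f)$ for every norm $f$ at bounded distance from $u$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A quasi-unipotent matrix generates a bounded group, so it fixes a norm. This gives a flat norm $o$ on a punctured disc, which we view as a half-cylinder. The function $d(u,o)\ge0$ is subharmonic and has finite Dirichlet integral. Its mean over circles is convex and has square-integrable derivative, so this mean is non-increasing towards the puncture. The sub-mean-value inequality then bounds $d(u,o)$.

(2) By (1), $d(u,u')$ is a bounded subharmonic function on $S$, hence constant. Apply Lemma \ref{lem_compare}.

(3) We may assume $E(f)<\infty$. Choose compactly supported functions $0\le\chi_h\le1$, equal to one on larger and larger compact sets, with $\|\nabla\chi_h\|_2\to0$. Let $f_h$ be the geodesic interpolation $(1-\chi_h)u+\chi_hf$. Then $E(u)\le E(f_h)$. Convexity of the metric gives
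\[
|\nabla f_h|\le(1-\chi_h)|\nabla u|+\chi_h|\nabla f|+d(u,f)|\nabla\chi_h|.
\]
Hence $\limsup E(f_h)\le E(f)$.
\end{proof}

The existence of harmonic norms rests on the following result.

\begin{thm}[{\cite[Theorem A]{DM}, extending \cite{GS,BDDM}}]\label{thm_DM}
Let $X$ be a smooth quasi-projective variety, $G$ a connected reductive group over $K$, and $\rho:\pi_1(X)\to G(K)$ a Zariski dense representation. There is a locally Lipschitz $\rho$-equivariant pluriharmonic map to the enlarged building of $G$ which has logarithmic energy growth. Outside a proper Zariski closed subset of $X$, it maps locally into an apartment.
\end{thm}

By the definition of logarithmic energy growth in \cite{DM}, this map has finite energy on every algebraic curve whose monodromies at the punctures have translation length zero. This includes every curve on which $\rho$ is quasi-unipotent.

\begin{prop}\label{prop_exist}
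Let $\cL$ be a semisimple local system on a smooth quasi-projective variety $X$. After a finite extension of $K$, it has a locally Lipschitz norm $u$ which is harmonic and of finite energy on every algebraic curve on which $\cL$ is quasi-unipotent.

If $X=X_I$ and $\cL$ is quasi-unipotent on the fibres $\Sigma_w$, then $q_k(u|_{\Sigma_w})/dz^k$ is holomorphic on $X_I$.
\end{prop}
\begin{proof}
Choose a finite Galois \'etale cover $X'\to X$ on which the Zariski closure $G$ of the monodromy is connected. The group $G$ is reductive, and we enlarge $K$ so that it is split. By \cite[Theorem 2.2.1]{La}, the enlarged building of $G$ embeds equivariantly in $\cB(H)$, with apartments mapped affinely into apartments. The embedding is isometric after the metric is renormalized on each factor, which affects neither harmonicity nor finiteness of energy. Theorem \ref{thm_DM} thus gives a pluriharmonic norm $u'$ on $X'$.

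Let $u$ be the barycentre of the Galois translates of $u'$. It descends to $X$. Consider a curve in $X'$ on which $\cL$ is quasi-unipotent. By Lemma \ref{lem_energy}, the translates are at constant distance from each other on this curve, and all have the same minimal energy. By convexity, the energy of $u$ is no larger \cite{KS}. So $u$ also minimizes energy and is harmonic. Moreover $q_k(u)=q_k(u')$ on the curve.

The function $q_k(u'|_{\Sigma_w})/dz^k$ is continuous on $X'$ by Lemma \ref{lem_compare}. Outside a proper Zariski closed subset it equals $\sum_h(\partial\xi_h/\partial z)^k$ with pluriharmonic $\xi_h$, so it is holomorphic there. Riemann's extension theorem finishes the proof.
\end{proof}

For a quasi-unipotent local system $\cL$ on a curve, we now define $q_k(\cL)=q_k(u)$, where $u$ is a harmonic norm of finite energy on the semisimplification of $\cL$. By Lemma \ref{lem_energy}(2), this does not depend on $u$ or on $K$.

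\begin{lem}\label{lem_ss}
If $\cL$ itself has a harmonic norm $u'$ of finite energy, then $q_k(u')=q_k(\cL)$.
\end{lem}
\begin{proof}
Let $\rho$ be the monodromy of $\cL$ and $\rho_0$ its semisimplification, and let $u$ be a harmonic norm of finite energy for $\rho_0$. Rescaling a basis adapted to a composition series gives conjugates $\rho_h$ of $\rho$ that converge to $\rho_0$.

Let $W$ be an open neighbourhood of a fundamental domain in the universal cover, whose ends are sectors at the punctures. Only finitely many $\gamma$ satisfy $\gamma W\cap W\ne\emptyset$. By Lemma \ref{lem_energy}(1), $u(W)$ is bounded, so its pointwise stabilizer is open. For large $h$, the maps $\rho_h(\gamma)$ and $\rho_0(\gamma)$ therefore agree on $u(W)$ for each of these $\gamma$.

It follows that $\gamma x\mapsto\rho_h(\gamma)u(x)$, for $x\in W$, is a well-defined $\rho_h$-equivariant map. It is locally a translate of $u$, so it is harmonic and has the same energy and the same $q_k$ as $u$. Compare it with $u'$ by Lemma \ref{lem_energy}(2).
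\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_spec}]
Property (S1) follows from the construction. For the other properties, replace $\cL$ by its semisimplification on $X_I$, and let $u$ be the norm of Proposition \ref{prop_exist}. By Lemma \ref{lem_ss}, $q_k(\cL|_w)=q_k(u|_{\Sigma_w})$. This gives (S2).

In the situation of (S4), all $\partial\xi_h/\partial z$ vanish. So $u$ is locally constant in each coordinate direction, hence constant. The monodromy then preserves a norm, and its eigenvalues have absolute value one.

It remains to prove (S3). Let $u_h$ be the restriction of $u$ to the fibre over $w^{(h)}$. We first show that $E(u_h)$ is bounded.

Choose concentric closed discs $B'\subsetneq B$ around $w_l$ that contain no other puncture of $\Sigma_w$. Extend $w$ to a configuration $w^0$ by a point $w^0_j\neq w_l$ in the interior of $B'$. For large $h$, there are orientation-preserving diffeomorphisms $\phi_h$ of $\PP^1$ with the following properties:
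\begin{itemize}
\item $\phi_h$ fixes $\infty$ and carries $w^0$ to $w^{(h)}$;
\item $\phi_h$ is a M\"obius transformation on $B'$;
\item outside $B$, the $\phi_h$ converge to the identity in $C^1$.
\end{itemize}
Each $\phi_h$ is isotopic to the identity through diffeomorphisms fixing $\infty$. Hence $\phi_h^*(\cL|_{w^{(h)}})\cong\cL|_{w^0}$.

The monodromy around the annulus $B\setminus B'$ is a local monodromy of $\partial_{jl}\cL$, so it fixes a norm. Using a partition of unity and barycentres, choose a Lipschitz norm $f$ on $\cL|_{w^0}$ that is flat on this annulus and near all punctures. The maps $\phi_h$ are uniformly quasiconformal outside the annulus. So the energies of $f\circ\phi_h^{-1}$ are bounded. By Lemma \ref{lem_energy}(1) and (3), the $E(u_h)$ are bounded too.

Let $\rho$ be the monodromy of $\partial_{jl}\cL$. We may regard the $u_h$ as $\rho$-equivariant maps over subsurfaces exhausting $\Sigma_w$. They have locally bounded Lipschitz constants. Choose $g_h\in\GL(H)$ such that $g_hu_h$ stays bounded at a base point.

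By properness and the Arzel\`a--Ascoli theorem, after passing to a subsequence, $g_hu_h$ converges locally uniformly to a map $u_\infty$, and $g_h\rho g_h^{-1}$ converges to a representation $\rho_\infty$. Then $\rho_\infty$ has the same character as $\rho$, and $u_\infty$ is a harmonic norm of finite energy for $\rho_\infty$. By Lemmas \ref{lem_compare} and \ref{lem_ss},
\[
q_k(u_h)\longrightarrow q_k(u_\infty)=q_k(\partial_{jl}\cL).
\]
The limit does not depend on the subsequence, which proves (S3).
\end{proof}

\begin{thebibliography}{BDDM}
\bibitem[An]{An} Y.~Andr\'e, \emph{$G$-functions and Geometry}, Vieweg, 1989.
\bibitem[BDDM]{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng, C.~Mese, \emph{Pluriharmonic maps into Euclidean buildings and symmetric differentials}, arXiv:2206.11835.
\bibitem[BFM]{BFM} P.~Belkale, N.~Fakhruddin, S.~Mukhopadhyay, \emph{Motivic factorization of KZ local systems and deformations of representation and fusion rings}, preprint, 2023.
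\bibitem[BKT]{BKT} Y.~Brunebarbe, B.~Klingler, B.~Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. 162 (2013).
\bibitem[De]{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[DF]{DF} V.~Dotsenko, V.~Fateev, \emph{Conformal algebra and multipoint correlation functions in 2D statistical models}, Nuclear Phys. B 240 (1984).
\bibitem[DGS]{DGS} B.~Dwork, G.~Gerotto, F.~Sullivan, \emph{An Introduction to $G$-functions}, Princeton Univ. Press, 1994.
\bibitem[DM]{DM} Y.~Deng, C.~Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.
\bibitem[EG]{EG} H.~Esnault, M.~Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020).
\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik, \emph{Tensor Categories}, Amer. Math. Soc.,2015.
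\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005).
\bibitem[Et]{Et} P.~Etingof, \emph{On Vafa's theorem for tensor categories}, Math. Res. Lett. 9 (2002).
\bibitem[Fa]{Fa} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.
\bibitem[Go]{Go} P.~Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459.
\bibitem[GS]{GS} M.~Gromov, R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[GZ]{GZ} B.~Gui, H.~Zhang, \emph{Analytic conformal blocks of $C_2$-cofinite vertex operator algebras III: the sewing-factorization theorems}, preprint, 2025. The theorem is restated in the introduction of arXiv:2508.04532.
\bibitem[HLZ]{HLZ} Y.-Z.~Huang, J.~Lepowsky, L.~Zhang, \emph{Logarithmic tensor category theory I--VIII}; Part VIII is arXiv:1110.1931.
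\bibitem[Hu]{Hu} Y.-Z.~Huang, \emph{Cofiniteness conditions, projective covers and the logarithmic tensor product theory}, J. Pure Appl. Algebra 213 (2009).
\bibitem[Ka]{Ka} N.~Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).
\bibitem[Ke]{Ke} K.~Kedlaya, \emph{$p$-adic Differential Equations}, Cambridge Univ. Press, 2010.
\bibitem[KS]{KS} N.~Korevaar, R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem[La]{La} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. 518 (2000).
\bibitem[Mc]{Mc} R.~McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.
\bibitem[Mo]{Mo} Y.~Moriwaki, \emph{Vertex operator algebra and parenthesized braid operad}, arXiv:2209.10443.
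\bibitem[Og]{Og} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. 51 (1984).
\bibitem[Pa]{Pa} A.~Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000).
\bibitem[SV]{SV} V.~Schechtman, A.~Varchenko, \emph{Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. 106 (1991).
\end{thebibliography}

\end{document}
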